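\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsthm,amsmath,amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{definition}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\newcommand\E{\mathop{\mathbb{E}}}
\newcommand\F{\mathbb{F}}
\newcommand\eps{\varepsilon}
\newcommand\cor{\operatorname{cor}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\inner[2]{\langle #1,#2\rangle}

\title{A Constant-Query Test for Correlation with Cubic Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Is there a test that reads a function $f\colon\F_2^n\to\F_2$ at a fixed number of points and detects whether $f$ is correlated with a cubic polynomial? The Gowers test does not, as it also detects non-classical cubics. Whether any other test does was asked by Hatami and Lovett.

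We answer this question positively, with an explicit test that makes $56$ queries. The queries form seven cubes indexed by the Fano plane, and they correspond to a configuration inside the dense model of the Boolean slice of Kalai, Lifshitz, Minzer and Ziegler. It follows that over $\F_2$ there are testable affine-invariant correlation problems that are not described by any Gowers norm. We also obtain tests for quartics over $\F_2$, for degree $p+1$ over every prime field $\F_p$, and for cubics on the slice.
\end{abstract}

\section{Introduction}
A function $f\colon\F_2^n\to\F_2$ is correlated with a polynomial if the two agree on a $1/2+\eps$ fraction of the inputs. A \emph{correlation test} reads $f$ at a number of points that depends on neither $n$ nor $\eps$, and its acceptance probability reveals whether $f$ has noticeable or negligible correlation with polynomials of a given degree. For degree $1$ the BLR test does this~\cite{BLR,BCHKS}. For degree $d$ the natural candidate is the Gowers test, which sums $f$ over a random cube of dimension $d+1$~\cite{AKKLR}, and Samorodnitsky~\cite{Sam} proved that it works for $d=2$.

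For $d=3$ it fails. Lovett, Meshulam and Samorodnitsky~\cite{LMS} and Green and Tao~\cite{GT} showed that the third binary digit of the Hamming weight passes with constant advantage, although it is correlated with no cubic. Tao and Ziegler~\cite{TZ} proved that what the Gowers test detects is correlation with the larger class of \emph{non-classical} polynomials. Hatami and Lovett~\cite{HL} then asked whether correlation with ordinary cubics over $\F_2$ admits any constant-query test; see also~\cite{HHL}. We show that it does. Consider the following \emph{Fano test}.
\begin{enumerate}
\item Sample $u_1,u_2,u_3,v_1,v_2,v_3\in\F_2^n$ uniformly and independently, and form the seven triples
\begin{gather*}
(u_2,u_3,v_1),\qquad (u_1,u_3,v_2),\qquad (u_1,u_2,v_3),\\
(u_1+u_2,\ u_3,\ v_1+v_2),\qquad (u_1+u_3,\ u_2,\ v_1+v_3),\qquad (u_1,\ u_2+u_3,\ v_2+v_3),\\
(u_1+u_3,\ u_2+u_3,\ v_1+v_2+v_3).
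\end{gather*}
\item For each triple $(h_1,h_2,h_3)$ sample a fresh uniform point $x$, and query $f$ at the eight points $x+\sum_j\omega_jh_j$, $\omega\in\{0,1\}^3$.
\item Accept if the $56$ answers sum to $0$.
\end{enumerate}

\begin{thm}\label{thm:cubic}
The Fano test always accepts a polynomial of degree at most $3$. For every $\eps>0$ there is $\delta>0$ such that the following hold for all $n$ and all $f\colon\F_2^n\to\F_2$.
\begin{enumerate}
\item If $f$ agrees with a polynomial of degree at most $3$ on at least a $1/2+\eps$ fraction of the inputs, then the test accepts with probability at least $1/2+\delta$.
\item If the test accepts with probability at least $1/2+\eps$, then $f$ agrees with a polynomial of degree at most $3$ on at least a $1/2+\delta$ fraction of the inputs.
\end{enumerate}
\end{thm}

\subsection{Method}
Our queries can be described in the setting of the dense model theorem of Kalai, Lifshitz, Minzer and Ziegler~\cite{KLMZ}. It says that the Gowers $U^k$ norm cannot tell the middle slice $\mathcal U_{2n}=\{z\in\{0,1\}^{2n}:|z|=n\}$ from its model $\mathcal D_{2n,k}=\{z:|z|\equiv n\bmod 2^{k-1}\}$, once both are normalized. The idea behind it is that the Hamming weights at the vertices of a cube control the atoms of the Venn diagram of its directions, with one power of two lost at each intersection. This comes from iterating the identity
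\begin{equation}\label{eq:venn}
|(a+b)\wedge c|=|a\wedge c|+|b\wedge c|-2|a\wedge b\wedge c|,
\end{equation}
where the addition on the left is over $\F_2$.

The same identity applies to our queries. Embed $(a,c)\in\F_2^3\times\F_2^3$ in $\{0,1\}^{12}$ as $(a,c,\mathbf 1+a+c,\mathbf 1)$, a vector of weight $6+2|a\wedge c|$. The seven triples of the test describe the cubes $c^\perp\times\{0,c\}$ for $c\ne0$, and all of these lie in the model $\mathcal D_{12,3}$. By~\eqref{eq:venn}, the number of vertices of such a cube that lie off the slice has the parity of the atom $|a\wedge b\wedge c|$, where $a,b$ span $c^\perp$. Over the seven cubes this number is odd, whereas every classical cubic sums to zero.

As a result, a non-classical cubic leaves an error term in the test, whose coefficient is the sum of the triple atoms. One has to worry that quadratic components of $f$ cancel this error. Their contribution is governed by the pairwise intersections $|a\wedge c|$, and these are even precisely because the cubes lie in the model. This gives soundness.

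Completeness is not automatic either, as the part of $f$ that is orthogonal to the cubic could cancel its contribution. Giving each cube its own base point makes the advantage of the test a sum of non-negative terms, and a Ramsey argument bounds one of them from below.

To state our main tool, let $\mathcal C_d$ be the class of sums of a classical polynomial of degree at most $d$ and a non-classical polynomial of degree at most $d-1$. Write $e(t)=e^{2\pi it}$ and
\[
\cor_d(F)=\max_{P\in\mathcal C_d}\big|\E_xF(x)e(-P(x))\big|.
\]
For $F\colon\F_2^n\to\mathbb R$, let $\Lambda(F)$ be the expectation of the product of $F$ over the $56$ queries.

\begin{thm}\label{thm:main}
For every $\eps>0$ there is $\delta>0$ such that for all $n$ and all $F\colon\F_2^n\to[-1,1]$,
\[
\cor_3(F)\ge\eps\ \Longrightarrow\ \Lambda(F)\ge\delta,
\qquad\qquad
\Lambda(F)\ge\eps\ \Longrightarrow\ \cor_3(F)\ge\delta.
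\]
\end{thm}

\subsection{Other applications}
\subsubsection{The Classification of Correlation Tests}
The main theorem of~\cite{HL} says that if correlation with an affine-invariant family over $\F_p$ can be tested with at most $p$ queries, then on balanced functions it is equivalent to the largeness of some Gowers norm. Theorem~\ref{thm:cubic} shows that the assumption on the field size cannot be dropped. Indeed, correlation with cubics is equivalent to no $U^k$ norm. For $k\le3$ this is witnessed by a random cubic, and for $k\ge4$ by the example of~\cite{LMS,GT}.

\subsubsection{Other Degrees and Fields}
Over $\F_p$, the Gowers test detects correlation with classical polynomials of degree $d$ exactly when $d\le p$~\cite{TZ,BSST}. We handle the first remaining degree in every characteristic. Here the correlation of $f\colon\F_p^n\to\F_p$ with $P$ is $|\E_xe((f(x)-P(x))/p)|$.

\begin{thm}\label{thm:general}
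Let $p$ be a prime and $d=p+1$, or let $p=2$ and $d=4$. There is a non-adaptive test with $O_p(1)$ queries that always accepts polynomials of degree at most $d$ and has the following property. For every $\eps>0$ there is $\delta>0$ such that
\begin{enumerate}
\item correlation at least $\eps$ with such a polynomial implies acceptance probability at least $1/2+\delta$;
\item acceptance probability at least $1/2+\eps$ implies correlation at least $\delta$ with such a polynomial.
\end{enumerate}
For every $d\ge p+1$ the same holds, with $O_{p,d}(1)$ queries, for correlation with $\mathcal C_d$.
\end{thm}

Correlation with classical polynomials of larger degree, starting from degree $5$ over $\F_2$, remains open. Our dependence of $\delta$ on $\eps$ is also very poor, since we use Ramsey's theorem for vector spaces.

\subsubsection{Testing on the Slice}
The low degree test of~\cite{KLMZ} yields correlation with a non-classical polynomial. Combining their theorem with ours gives a classical cubic.

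\begin{thm}\label{thm:slice}
For every $\eps>0$ there are $\delta>0$ and $n_0$ such that both items of Theorem~\ref{thm:cubic} hold for functions $f\colon\mathcal U_{2n}\to\F_2$ with $n\ge n_0$. Here agreement is measured on $\mathcal U_{2n}$, and the test is conditioned on all of its queries lying in $\mathcal U_{2n}$.
\end{thm}

\subsection{Other related works}
The closest earlier positive result that we know is due to Hatami and Lovett~\cite{HL13}. It estimates the distance to cubics up to $\eps$, with a number of queries that grows as $\eps\to0$. The description of non-classical polynomials through their top multilinear forms is from~\cite{TZ}; see~\cite{Tidor} for the cubic case. The difference between a set that annihilates classical cubics and one that can be weighted to annihilate non-classical ones is familiar in quantum coding, as the difference between triorthogonal and divisible codes~\cite{BH,Haah}.

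\section{Preliminaries}
Let $\F=\F_p$ and $d\ge p+1$. For Theorem~\ref{thm:cubic} the reader may take $p=2$ and $d=3$ throughout. For $F,G\colon\F^n\to\mathbb C$ let $\inner FG=\E_xF(x)\overline{G(x)}$ and $\partial_hF(x)=F(x+h)\overline{F(x)}$. Set
\[
\Delta_F(h_1,\ldots,h_d)=\E_x\partial_{h_1}\cdots\partial_{h_d}F(x),
\qquad
\|F\|_{U^{d+1}}^{2^{d+1}}=\E_h|\Delta_F(h)|^2 .
\]
Replacing $F$ by $G$ one vertex at a time and applying the Gowers--Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:gcs}
\|\Delta_F-\Delta_G\|_2\le2^d\,\|F-G\|_{U^{d+1}}\max\big(\|F\|_{U^{d+1}},\|G\|_{U^{d+1}}\big)^{2^d-1}.
\end{equation}

\paragraph{Non-classical polynomials:}
For $P\colon\F^n\to\mathbb R/\mathbb Z$ let $D_hP(x)=P(x+h)-P(x)$. We call $P$ a polynomial of degree at most $d$ if all its derivatives of order $d+1$ vanish. By~\cite[Lemma 1.7]{TZ}, these are the functions with a (unique) normal form
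\[
P(x)=P(0)+\sum_{k\ge0}\ \sum_{\substack{0\le s_1,\ldots,s_n<p\\ 0<\sum s_i\le d-k(p-1)}}c_{s,k}\,\frac{|x_1|^{s_1}\cdots|x_n|^{s_n}}{p^{k+1}},
\qquad c_{s,k}\in\{0,\ldots,p-1\},
\]
where $|x_i|\in\{0,\ldots,p-1\}$ represents $x_i$. The largest $k$ that occurs is the \emph{depth} of $P$. If $P(0)=0$ and $P$ is non-zero of depth $k$, then $P$ has order $p^{k+1}$. The degree of $pP$ is at most $d-p+1$.

We identify $\F$ with $\frac1p\mathbb Z/\mathbb Z$. The \emph{classical} polynomials are those with values in this subgroup, and they are the usual polynomials over $\F$. If $P$ has degree at most $d$, then
\[
T_P(h_1,\ldots,h_d)=D_{h_1}\cdots D_{h_d}P
\]
is a symmetric $\F$-valued multilinear form. By Cauchy--Schwarz, $|\E e(P)|^{2^d}\le\E e(T_P)$.

\begin{fact}\label{fact:digits}
Let $d=p+1$, or let $p=2$ and $d=4$. Then every $F$ has correlation at least $p^{-6}\cor_d(F)$ with a classical polynomial of degree at most $d$.
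\end{fact}
\begin{proof}
Up to a constant, $P\in\mathcal C_d$ equals $P_0+N_1/p^2+N_2/p^3$. Here $P_0$ is classical of degree at most $d$, and $N_k$ is a sum of integer lifts of monomials of degree at most $s_k$. If $d=p+1$ then $s_1=1$ and $N_2=0$. In the other case $s_1=2$ and $s_2=1$.

By Lucas's theorem, the digit of $p^j$ in $N_k$ is $\binom{N_k}{p^j}\bmod p$. By Vandermonde's identity this is a classical polynomial of degree at most $s_kp^j$, which is at most $d$ for $j\le k$. So $e(P)$ is a function of at most six classical polynomials of degree at most $d$. Expand this function in characters of $\F^6$.
\end{proof}

We use three known results. The first is the inverse theorem of Tao and Ziegler~\cite{TZ}.

\begin{thm}\label{thm:inverse}
For every $\eta>0$ there is $\kappa>0$ such that if $|F|\le2$ and $\|F\|_{U^{d+1}}\ge\eta$, then $|\inner F{e(P)}|\ge\kappa$ for some polynomial $P$ of degree at most $d$.
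\end{thm}

It has the following standard consequence. If $|F|\le1$, there are $C\le\kappa^{-2}$ polynomials of degree at most $d$, vanishing at $0$, such that
\begin{equation}\label{eq:reg}
G=\E[F\mid P_1,\ldots,P_C]\qquad\text{satisfies}\qquad\|F-G\|_{U^{d+1}}\le\eta.
\end{equation}
Indeed, as long as~\eqref{eq:reg} fails, adding a polynomial that is correlated with $F-G$ increases $\|G\|_2^2$ by at least $\kappa^2$.

The second is the case of three variables of the relation between analytic rank and partition rank~\cite{Janzer,Mil}.

\begin{thm}\label{thm:rank}
If a trilinear form $T$ on an $\F_2$-vector space has $\E e(T)\ge\theta>0$, then $T$ vanishes on $H\times H\times H$ for a subspace $H$ of codimension $O_\theta(1)$.
\end{thm}

The third is due to Graham, Leeb and Rothschild~\cite{GLR}.

\begin{thm}\label{thm:ramsey}
For all $k\le t$ there is $R$ such that every $2$-colouring of the $k$-dimensional subspaces of $\F^R$ is constant on the $k$-dimensional subspaces of some $t$-dimensional subspace.
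\end{thm}

\section{Proof of Theorem~\ref{thm:main}}
\subsection{Auxiliary Tools}
We first isolate the properties of the queries that the proof needs. Let $U=\F^r$ and $V=\F^3$. A \emph{cube} is a tuple $K=(h_1,\ldots,h_{d-1},c)$, where $c\in V$ is non-zero and $h_1,\ldots,h_{d-1}\in U$ are the rows of a full-rank matrix in reduced row echelon form. Its vertices are the points $K(\omega)=\sum_{j<d}\omega_jh_j+\omega_dc$ of $U\oplus V$, for $\omega\in\{0,1\}^d$.

\begin{definition}\label{def:pattern}
A \emph{separating pattern} consists of cubes $K_1,\ldots,K_m$ and a polynomial $W$ on $U\oplus V$, of degree at most $d$ and depth at most $1$ and with $W(0)=0$, such that:
\begin{itemize}
\item[(P1)] $pW$ vanishes at every vertex of every $K_i$.
\item[(P2)] A vector $\mu\in\F^m$ satisfies $\sum_i\mu_iT_P(K_i)=0$ for all classical $P$ of degree at most $d$ if and only if $\mu$ is constant.
\item[(P3)] $\sum_iT_W(K_i)\ne0$.
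\end{itemize}
\end{definition}

\begin{lemma}\label{lem:fano}
Let $p=2$, $d=3$ and $r=3$. For each non-zero $c\in V$ take the cube $(a,b,c)$, where $a,b$ is the reduced echelon basis of $c^\perp$. With $W(a,c)=|a\wedge c|/4$, these seven cubes form a separating pattern.
\end{lemma}
\begin{proof}
Property (P1) says that $|a\wedge c|$ is even at each vertex $(a,c)$, which holds by construction.

For (P2), only monomials with two variables from $U$ and one from $V$ contribute. Such a monomial gives $(a_jb_k+a_kb_j)c_l$ on the cube $(a,b,c)$. The cross product of $a$ and $b$ is non-zero and orthogonal to both, so it equals $c$. Hence this value is $c_ic_l$, where $\{i,j,k\}=\{1,2,3\}$. The six functions $c_ic_l$ with $i\le l$ are linearly independent on the seven non-zero vectors, and each has even weight. So exactly the constant vectors are orthogonal to all of them.

For (P3), identity~\eqref{eq:venn} gives $T_W(a,b,c)=|a\wedge b\wedge c|/2$. The vectors $a$ and $b$ have disjoint supports unless $c=111$. In that case $a=101$, $b=011$ and $|a\wedge b\wedge c|=1$.
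\end{proof}

Fix a separating pattern. Let $E=U\oplus V\oplus\F^m$, and let $Y\subseteq E$ consist of the points $y=(K_i(\omega),e_i)$, with signs $\sigma(y)=(-1)^{d-|\omega|}$. For a uniformly random linear map $X\colon E\to\F^n$ define
\[
\Lambda(F)=\E_X\prod_{i=1}^m\Delta_F(XK_i).
\]
The points $Xe_i$ serve as independent base points. Thus $\Lambda(F)$ is the expectation of the product of the values $F(Xy)$, $y\in Y$, conjugated where $\sigma(y)=-1$. For the pattern of Lemma~\ref{lem:fano} this is the quantity in Theorem~\ref{thm:main}, with $u_j$ and $v_j$ the images of the basis vectors of $U$ and $V$.

Each tuple $XK_i$ is uniformly distributed, so~\eqref{eq:gcs} gives
\begin{equation}\label{eq:stable}
|\Lambda(F)-\Lambda(G)|\le m2^d\|F-G\|_{U^{d+1}}\qquad\text{whenever }|F|,|G|\le1.
\end{equation}
Also, $\Delta_{Fe(P)}=e(T_P)\Delta_F$ for $P$ of degree at most $d$. By (P2), it follows that
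\begin{equation}\label{eq:invariant}
\Lambda(F\,e(P))=\Lambda(F)\qquad\text{for all }P\in\mathcal C_d.
\end{equation}

\begin{lemma}\label{lem:unique}
Suppose that $\mu\in\F^Y$ satisfies $\sum_y\mu_yM(y)=0$ for every classical polynomial $M$ on $E$ of degree at most $d$ with $M(0)=0$. Then $\mu$ is a multiple of $\sigma$.
\end{lemma}
\begin{proof}
First take $M$ to be the coordinate of $e_i$ times a polynomial of degree at most $d-1$ on $U\oplus V$. The directions of $K_i$ are linearly independent, so the restriction of $\mu$ to the $i$th cube is orthogonal to every monomial in $\omega$ of degree less than $d$. It therefore equals $\mu_i\sigma$ for a scalar $\mu_i$. Now take $M$ to be a polynomial on $U\oplus V$. We get $\sum_i\mu_iT_M(K_i)=0$, so the $\mu_i$ are equal by (P2).
\end{proof}

\subsection{The Main Argument}
We begin with completeness, which we prove for an arbitrary separating pattern.

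\begin{claim}\label{claim:complete}
For every $F$ the number $\Lambda(F)$ is real and non-negative. For every $\eps>0$ there is $\delta>0$ such that $|F|\le1$ and $\cor_d(F)\ge\eps$ imply $\Lambda(F)\ge\delta$.
\end{claim}
\begin{proof}
Put $k=d-1$. For $h=(h_1,\ldots,h_k)$ write $\partial_hF=\partial_{h_1}\cdots\partial_{h_k}F$ and $\psi(h)=\E_x\partial_hF(x)$. By Parseval,
\[
\Delta_F(h,c)=\sum_{\xi\in\F^n}|\widehat{\partial_hF}(\xi)|^2e(\xi\cdot c/p).
\]
Write $K_i=(h^i,c^i)$, and let $\alpha,\gamma$ be the restrictions of $X$ to $U,V$. For any $\xi_1,\ldots,\xi_m$, the average of $e(\sum_i\xi_i\cdot\gamma c^i/p)$ over $\gamma$ is $0$ or $1$. Hence $\Lambda(F)$ is a sum of non-negative terms. Keeping the term in which all $\xi_i$ vanish, we get
\begin{equation}\label{eq:positive}
\Lambda(F)\ge\E_\alpha\prod_{i=1}^m|\psi(\alpha h^i)|^2 .
\end{equation}

By~\eqref{eq:invariant} we may assume that $|\E F|\ge\eps$. Let $\rho=\eps^{2^k}$. If $z,z'$ are independent and identically distributed in $\F^n$, then every function $H$ satisfies
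\[
\E_{z,z'}\E_x\partial_{z-z'}H(x)=\E_x\big|\E_zH(x+z)\big|^2\ge|\E H|^2.
\]
Applying this $k$ times, together with Jensen's inequality, gives
\begin{equation}\label{eq:cs}
\E\,\psi(z_1-z_1',\ldots,z_k-z_k')\ge\rho
\end{equation}
for independent $z_j,z_j'$ such that $z_j'$ has the same law as $z_j$.

Choose an integer $s\ge\max(r,4k/\rho)$, and take $R$ from Theorem~\ref{thm:ramsey} with $t=ks$. Let $A\colon\F^R\to\F^n$ be any linear map. Call a $k$-dimensional subspace of $\F^R$ \emph{good} if its reduced echelon basis $h$ has $|\psi(Ah)|\ge\rho/2$. There is a $t$-dimensional subspace whose $k$-dimensional subspaces are all good or all not good. Let $w_1,\ldots,w_t$ be its reduced echelon basis. The map $\F^t\to\F^R$ defined by this basis takes reduced echelon tuples to reduced echelon tuples.

We show that the common colour is good. Split $w_1,\ldots,w_t$ into $k$ consecutive groups of size $s$. Apply~\eqref{eq:cs} with $z_j=Aw_{i_j}$ and $z_j'=Aw_{i_j'}$, where $i_j,i_j'$ are uniform in the $j$th group. The probability that $i_j=i_j'$ for some $j$ is at most $\rho/4$. So some choice with $i_j\ne i_j'$ for all $j$ has $|\psi|\ge\rho/2$. Negating a direction conjugates $\psi$, so we may assume that $i_j<i_j'$. Then $(w_{i_j}-w_{i_j'})_j$ is a reduced echelon basis of a good subspace.

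Therefore the injection $\iota\colon U\to\F^R$ given by $w_1,\ldots,w_r$ has $|\psi(A\iota h^i)|\ge\rho/2$ for all $i$. There are at most $p^{Rr}$ injections, and for each fixed one $A\iota$ is uniform when $A$ is. So the right side of~\eqref{eq:positive} is at least $p^{-Rr}(\rho/2)^{2m}$.
\end{proof}

For the rest of this section $p=2$, $d=3$, and the pattern is that of Lemma~\ref{lem:fano}, so that $\dim E=13$ and $|Y|=56$. For a polynomial $Q$ of degree at most $3$ let
\[
B_Q(h,h')=T_Q(h,h,h').
\]
This form is bilinear, since $T_Q$ is symmetric and the characteristic is $2$. It is additive in $Q$. Since $D_h^2=-2D_h$, it is the second derivative of $2Q$. We call its rank the \emph{defect} of $Q$.

\begin{claim}\label{claim:low}
If $Q$ has defect at most $R$, then $|\inner F{e(Q)}|\le2^R\cor_3(F)$ for every $F$.
\end{claim}
\begin{proof}
On each coset of $\ker B_Q$ the polynomial $2Q$ has degree at most $1$. So the normal form of $Q$ on this coset contains no term $|x_i||x_j|/4$ and no term $|x_i|/8$. Thus $Q$ agrees there with an element of $\mathcal C_3$. The indicator of the coset is an average of signed characters, so each of the at most $2^R$ cosets contributes at most $\cor_3(F)$.
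\end{proof}

The next claim is where the Venn atoms enter.

\begin{claim}\label{claim:defect}
For every $\theta>0$ there is $R\ge1$ such that the following hold for polynomials of degree at most $3$.
\begin{enumerate}
\item If $|\E e(Q)|\ge\theta$, then $Q$ has defect at most $R$.
\item If $\big|\E_Xe\big(\sum_{y\in Y}Q_y(Xy)\big)\big|\ge\theta$, then every $Q_y$ has defect at most $R$.
\end{enumerate}
\end{claim}
\begin{proof}
In the first item $\E e(T_Q)\ge\theta^8$. By Theorem~\ref{thm:rank}, $B_Q$ vanishes on $H\times H$ for a subspace $H$ of codimension $O_\theta(1)$, so its rank is $O_\theta(1)$.

For the second item, let $\Phi(X)=\sum_yQ_y(Xy)$, a polynomial of degree at most $3$ on $\Hom(E,\F_2^n)$. In the same way, $T_\Phi$ vanishes on a subspace of codimension $O_\theta(1)$. This subspace contains $\Hom(E,H)$ for some $H\le\F_2^n$ of codimension $O_\theta(1)$. Evaluating $T_\Phi$ on maps of rank one, we find that
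\[
\sum_y\phi(y)\phi'(y)\phi''(y)\,T_{Q_y}(h,h',h'')=0
\]
for all linear forms $\phi,\phi',\phi''$ on $E$ and all $h,h',h''\in H$. Over $\F_2$, such products span the polynomials of degree at most $3$ that vanish at $0$. By Lemma~\ref{lem:unique}, all the forms $T_{Q_y}$ coincide on $H$.

Fix any $y_0\in Y$, and let $Q$ be the restriction of $Q_{y_0}$ to $H$. By averaging, there is $X_0$ such that $|\E_Xe(\Phi(X_0+X))|\ge\theta$, where now $X$ ranges over $\Hom(E,H)$. For $h\in H$ we can write
\[
Q_y(X_0y+h)=\sigma(y)Q(h)+q_y(h),
\]
with $q_y$ of degree at most $2$. Let $\beta_y$ be the second derivative of $q_y$, which is a bilinear form. Then
\[
\Phi(X_0+X)=\sum_{i=1}^7T_Q(XK_i)+\sum_yq_y(Xy).
\]
Write $K_i=(a^i,b^i,c^i)$, and expand the first sum in the variables $u_j,v_l\in H$. For $j<k$ the coefficient of $T_Q(u_j,u_k,v_l)$ is $\sum_i(a^i_jb^i_k+a^i_kb^i_j)c^i_l$, which is zero by (P2). What remains is
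\[
\sum_{i=1}^7T_Q(XK_i)=\sum_{j,l}\Big(\sum_ia^i_jb^i_jc^i_l\Big)B_Q(u_j,v_l).
\]
Let $y^U$ and $y^V$ be the components of $y$ in $U$ and $V$. The mixed derivative of $\Phi(X_0+X)$ in the two variables $u_j$ and $v_j$ is thus the bilinear form
\[
M_j=\Big(\sum_ia^i_jb^i_jc^i_j\Big)B_Q+\sum_yy^U_jy^V_j\,\beta_y .
\]
Two applications of Cauchy--Schwarz give $\theta^4\le\E e(M_j)=2^{-\operatorname{rank}M_j}$. On the other hand,
\[
M_1+M_2+M_3=\Big(\sum_i|a^i\wedge b^i\wedge c^i|\Big)B_Q+\sum_y|y^U\wedge y^V|\,\beta_y=B_Q,
\]
because the first coefficient is odd by (P3) and the others are even by (P1). So $B_Q$ has rank at most $12\log_2(1/\theta)$. The defect of $Q_{y_0}$ exceeds this by at most twice the codimension of $H$.
\end{proof}

\begin{claim}\label{claim:sound}
For every $\eta\in(0,1)$ there is $A$ such that $\Lambda(F)\le58\eta+A\sqrt{\cor_3(F)}$ for all $F\colon\F_2^n\to[-1,1]$.
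\end{claim}
\begin{proof}
Take $G$ as in~\eqref{eq:reg}. By~\eqref{eq:stable}, $\Lambda(F)\le\Lambda(G)+56\eta$. The $P_i$ take values in $\frac18\mathbb Z/\mathbb Z$. Fourier expansion on $(\mathbb Z/8\mathbb Z)^C$ therefore gives
\[
G=\sum_{s=1}^Nc_se(Q_s),\qquad |c_s|\le1,\qquad N=8^C=O_\eta(1),
\]
where each $Q_s$ is an integer combination of the $P_i$. In particular $\inner G{e(Q_s)}=\inner F{e(Q_s)}$.

Let $\theta=\eta^2N^{-56}$, and take $R$ from Claim~\ref{claim:defect}. For some $0\le j\le N$, no $Q_s$ has defect in the interval $(jR,(j+1)R]$. Write $G=G_0+G_1$, where $G_0$ collects the terms of defect at most $jR$.

If $Q_s$ occurs in $G_1$ and $Q_t$ occurs in $G_0$, then $Q_s-Q_t$ has defect greater than $R$. The first item of Claim~\ref{claim:defect} gives $|\inner{G_1}{G_0}|\le N^2\theta\le\eta^2$. Together with Claim~\ref{claim:low}, this yields
\[
\|G_0\|_2^2=\inner F{G_0}-\inner{G_1}{G_0}\le N2^{NR}\cor_3(F)+\eta^2 .
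\]

Now substitute $G=G_0+G_1$ in one of the $56$ factors of $\Lambda(G)$. The other factors are bounded by $1$, so the term with $G_0$ is at most $\|G_0\|_2$ in absolute value. In the term with $G_1$, expand every factor into phases. There are at most $N^{56}$ resulting averages, and each involves a polynomial of defect greater than $R$. By the second item of Claim~\ref{claim:defect}, each is smaller than $\theta$. Hence $\Lambda(G)\le\|G_0\|_2+\eta^2$, and the claim follows.
\end{proof}

Claims~\ref{claim:complete} and~\ref{claim:sound} together prove Theorem~\ref{thm:main}.

\section{Applications}
\subsection{Proof of Theorem~\ref{thm:cubic}}
Let $F=(-1)^f$. The test accepts with probability $(1+\Lambda(F))/2$. If $f$ has degree at most $3$, this is $1$ by~\eqref{eq:invariant}. If $f$ agrees with a cubic on a $1/2+\eps$ fraction of the inputs, then $\cor_3(F)\ge2\eps$, and Theorem~\ref{thm:main} gives the first item.

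Conversely, if $\Lambda(F)\ge2\eps$, then Theorem~\ref{thm:main} and Fact~\ref{fact:digits} give a classical $P$ of degree at most $3$ with $|\E(-1)^{f+P}|\ge\Omega_\eps(1)$. Either $P$ or $P+1$ satisfies the second item.\qed

\subsection{Proof of Theorem~\ref{thm:general}}
We first need a pattern for each $p$ and $d$.

\begin{lemma}\label{lem:exists}
A separating pattern exists for every prime $p$ and every $d\ge p+1$.
\end{lemma}
\begin{proof}
Let $U=\F^{d-1}\oplus\F^3$, with points $(w,a)$, and let $e_1,\ldots,e_{d-1}$ be the standard basis of the first summand. Put
\[
W(w,a,c)=\frac1{p^2}\prod_{j=p+1}^{d-1}|w_j|\ \sum_{l=1}^3|a_l||c_l| .
\]
This polynomial has degree $d$ and depth $1$. Call a cube \emph{admissible} if it has the form $(e_1+a_1,\ldots,e_{d-1}+a_{d-1},c)$ with $a_j\in\F^3$ and $a_j\cdot c=0$ for all $j$. Then $pW$ vanishes at the vertices of every admissible cube.

We show that no classical $P$ of degree at most $d$ has $T_P=T_W$ on all admissible cubes. Suppose that one does, and define
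\[
S(a_1,\ldots,a_p;c)=(T_W-T_P)(a_1,\ldots,a_p,e_{p+1},\ldots,e_{d-1},c).
\]
This form is multilinear, and symmetric in the $a_j$. By multilinearity it vanishes whenever all $a_j$ are orthogonal to $c$. Since $(1+D_a)^p=1$, we have $D_a^p=-\sum_{j=1}^{p-1}\binom pjD_a^j$. All of these coefficients are divisible by $p$, and $pP=0$. Applying the identity to $D_{e_{p+1}}\cdots D_{e_{d-1}}D_c(W-P)$, whose product with $p$ is a linear function, gives
\[
S(a,\ldots,a;c)=-a\cdot c .
\]

Write $S_h(a,c)=S(a,h,\ldots,h;c)$. Suppose that
\[
h\cdot c=h\cdot c'=a\cdot c'=a'\cdot c=0,\qquad a\cdot c=a'\cdot c'=1 .
\]
Then $S_h(a-a',c+c')$, $S_h(a,c')$ and $S_h(a',c)$ all vanish, so $S_h(a,c)=S_h(a',c')$.

Let $b_1,b_2,b_3$ be the standard basis of $\F^3$. With $h=b_3$ we get $S_{b_3}(b_1,b_1)=S_{b_3}(b_2,b_2)$; call this value $\tau$. With $h=b_1+tb_3$, $(a,c)=(b_2,b_2)$ and $(a',c')=(b_3,b_3-tb_1)$ we get
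\[
S_{b_1+tb_3}(b_2,b_2)=S_{b_1+tb_3}(b_3,b_3)-t\,S_{b_1+tb_3}(b_3,b_1)\qquad\text{for all }t\in\F .
\]
Both sides are polynomials in $t$ of degree at most $p-1$, because $S(b_3,\ldots,b_3;b_1)=0$. Comparing the coefficients of $t^{p-1}$ gives $\tau=-1-(p-1)\tau=\tau-1$, a contradiction.

By duality, there is a vector $\mu$ indexed by admissible cubes with $\sum_K\mu_KT_P(K)=0$ for all classical $P$ of degree at most $d$, and with $\sum_K\mu_KT_W(K)\ne0$. Choose it with minimal support. Any other vector $\mu'$ supported there that annihilates all the $T_P$ is a multiple of $\mu$. Otherwise some non-zero $\mu'-t\mu$ annihilates $T_W$ as well, and subtracting a multiple of it from $\mu$ shrinks the support. Finally, multiply the last direction of each $K$ in the support by $\mu_K$. The resulting cubes satisfy (P1)--(P3).
\end{proof}

Fix such a pattern, and let $q=|Y|$. The test samples $X$, computes $s=\sum_y\sigma(y)f(Xy)\in\F_p$, and accepts with probability $(1+\cos(2\pi s/p))/2$. Its acceptance probability is $(1+\Lambda(F))/2$, where $F=e(f/p)$. In view of~\eqref{eq:invariant}, Claim~\ref{claim:complete} and Fact~\ref{fact:digits}, it remains to show that $\Lambda(F)$ is small when $\cor_d(F)$ is. Adding dummy variables changes neither quantity, so we may assume that $n\ge\dim E+d$.

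Say that $\lambda\in\mathbb Z^Y$ \emph{annihilates the type} of $P$ if $\sum_y\lambda_yQ(Xy)=0$ for all $X$ and all $Q$ that vanish at $0$ and have the same degree and depth as $P$.

\begin{claim}\label{claim:type}
If $\lambda$ annihilates the type of a polynomial of degree $d$ and depth $k\ge1$, then $p$ divides every $\lambda_y$.
\end{claim}
\begin{proof}
Let $X$ be the inclusion of $E$ as the first coordinates of $\F^n$. Let $M$ be a polynomial on $E$ of degree at most $d$ and depth at most $1$, with $M(0)=0$. Adding a monomial of degree $d$ and depth $k$ in the remaining coordinates gives a polynomial of the required type. Hence $\sum_y\lambda_yM(y)=0$.

By Lemma~\ref{lem:unique}, $\lambda=\mu\sigma+p\lambda'$ for some $\mu\in\mathbb Z$ and $\lambda'\in\mathbb Z^Y$. Taking $M=W$ and using (P1), we get $\mu\sum_iT_W(K_i)=0$. By (P3), $p$ divides $\mu$.
\end{proof}

In place of Claim~\ref{claim:defect} we now use the theory of regular polynomial factors. Call non-zero polynomials $P_1,\ldots,P_C$ that vanish at $0$ \emph{$\zeta$-orthogonal} if, for all $\lambda^1,\ldots,\lambda^C\in\mathbb Z^Y$, either each $\lambda^i$ annihilates the type of $P_i$, or
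\[
\Big|\E_Xe\Big(\sum_{i,y}\lambda^i_yP_i(Xy)\Big)\Big|\le\zeta .
\]
The coordinates of each $y\in Y$ in $\F^m$ sum to $1$, so the maps $X\mapsto Xy$ are affine forms. The following is thus the regularization lemma of~\cite{TZ}, combined with the near-orthogonality theorem for affine forms of Bhattacharyya, Fischer, Hatami, Hatami and Lovett~\cite{BFHHL}.\footnote{The regularization is meant in the sense of~\cite{TZ}, in which multiplying a member of positive depth by $p$ lowers its degree by exactly $p-1$.}

\begin{thm}\label{thm:orth}
For every function $\zeta\colon\mathbb Z_{\ge0}\to(0,1)$ and every $C'$ there is $C''$ with the following property. Any $C'$ polynomials of degree at most $d$ on $\F^n$ are functions of a $\zeta(C)$-orthogonal list of $C\le C''$ polynomials of degree at most $d$.
\end{thm}

Fix $\eta\in(0,1)$ and let $\zeta(C)=\eta p^{-dC(q+1)}$. Run the argument for~\eqref{eq:reg}, applying Theorem~\ref{thm:orth} after each step; refining the list does not decrease $\|G\|_2$. We obtain~\eqref{eq:reg} with a $\zeta$-orthogonal list, where $\zeta=\zeta(C)$ and $C=O_\eta(1)$. Expand
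\[
G=\sum_\kappa c_\kappa e(P_\kappa),\qquad P_\kappa=\sum_i\kappa_iP_i,\qquad|c_\kappa|\le1,
\]
where $\kappa_i$ ranges over the residues modulo the order of $P_i$. There are $N\le p^{dC}$ terms.

Orthogonality, applied at a single point of $Y$, gives $|\E e(P_\kappa)|\le\zeta$ for $\kappa\ne0$. So $c_\kappa$ is within $N\zeta$ of $\inner G{e(P_\kappa)}=\inner F{e(P_\kappa)}$. In particular,
\[
|c_\kappa|\le\cor_d(F)+N\zeta\qquad\text{whenever }P_\kappa\in\mathcal C_d .
\]

Now expand $\Lambda(G)$ into $N^q$ terms, each indexed by a choice of $\kappa(y)$ for every $y\in Y$. Consider a term that exceeds $\zeta$ in absolute value. For each $i$, the vector $(\sigma(y)\kappa_i(y))_y$ annihilates the type of $P_i$. By Claim~\ref{claim:type}, $p$ divides $\kappa_i(y)$ whenever $P_i$ has degree $d$ and positive depth. Since $pP_i$ has degree less than $d$, every $P_{\kappa(y)}$ lies in $\mathcal C_d$. So the term is at most $\cor_d(F)+N\zeta$. Using~\eqref{eq:stable}, we conclude that
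\[
\Lambda(F)\le q\eta+N^q\big(\cor_d(F)+N\zeta\big)\le(q+1)\eta+O_\eta(\cor_d(F)).\qed
\]

\subsection{Proof of Theorem~\ref{thm:slice}}
We return to the Fano pattern, and work on $\F_2^{2n}$. Let
\[
\nu=\frac{\E[1_{\mathcal D_{2n,8}}]}{\E[1_{\mathcal U_{2n}}]}\,1_{\mathcal U_{2n}},
\]
so that $2^{-8}\le\E\nu\le1$ for large $n$. By~\cite[Theorem 1.2]{KLMZ}, the non-negative function $\nu+1-1_{\mathcal D_{2n,8}}$ is within $o(1)$ of $1$ in the $U^8$ norm. The dense model theorem of Dodos and Kanellopoulos~\cite[Corollary 4.4]{DK} then gives the following, as in~\cite[Section 4]{KLMZ}. For every $\eta\in(0,1)$ and all large $n$, each real $F$ with $|F|\le\nu$ has a model $\tilde F\colon\F_2^{2n}\to[-1,1]$ with $\|F-\tilde F\|_{U^4}\le\eta$. In particular, the correlations of $F$ and $\tilde F$ with any cubic differ by at most $\eta$.

We next compare $\Lambda(F)$ with $\Lambda(\tilde F)$, using the atom count of~\cite[Lemma 3.2]{KLMZ}. With probability $1-2^{-\Omega(n)}$, all eight atoms of the Venn diagram of a random triple $h$ have size at least $n/8$. The weights of the eight vertices of the cube at $x$ determine the weight of $x$ on each atom. So for such $h$, all eight vertices lie in the slice with probability $O(n^{-4})$. Since $\nu=O(\sqrt n)$, we get $|\Delta_F(h)|\le\Delta_\nu(h)=O(1)$. For the other triples, $|\Delta_F(h)|\le n^{O(1)}$. Together with~\eqref{eq:gcs}, this gives
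\[
\Lambda(\nu)=O(1),\qquad|\Lambda(F)-\Lambda(\tilde F)|\le O(\eta)+o(1),
\]
with absolute implied constants.

For small $\eta$, a model of $\nu$ has mean at least $2^{-9}$. Applying Theorem~\ref{thm:main} to it shows that $\Lambda(\nu)=\Theta(1)$. Now let $F=(-1)^f\nu$. If the conditioned test accepts with probability $\pi$, then
\[
\Lambda(F)=(2\pi-1)\Lambda(\nu),\qquad\inner F{(-1)^P}=\E[\nu]\E_{x\in\mathcal U_{2n}}(-1)^{f(x)+P(x)} .
\]
Both items follow by applying Theorem~\ref{thm:main} and Fact~\ref{fact:digits} to $\tilde F$, with $\eta$ sufficiently small in terms of $\eps$.\qed

\begin{thebibliography}{99}
\bibitem{AKKLR} N.~Alon, T.~Kaufman, M.~Krivelevich, S.~Litsyn and D.~Ron. Testing Reed--Muller codes. \emph{IEEE Trans. Inform. Theory}, 2005.
\bibitem{BCHKS} M.~Bellare, D.~Coppersmith, J.~H{\aa}stad, M.~Kiwi and M.~Sudan. Linearity testing in characteristic two. \emph{IEEE Trans. Inform. Theory}, 1996.
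\bibitem{BSST} A.~Berger, A.~Sah, M.~Sawhney and J.~Tidor. Non-classical polynomials and the inverse theorem. \emph{Math. Proc. Cambridge Philos. Soc.}, 2022.
\bibitem{BFHHL} A.~Bhattacharyya, E.~Fischer, H.~Hatami, P.~Hatami and S.~Lovett. Every locally characterized affine-invariant property is testable. \emph{STOC}, 2013.
\bibitem{BLR} M.~Blum, M.~Luby and R.~Rubinfeld. Self-testing/correcting with applications to numerical problems. \emph{J. Comput. System Sci.}, 1993.
\bibitem{BH} S.~Bravyi and J.~Haah. Magic-state distillation with low overhead. \emph{Phys. Rev. A}, 2012.
\bibitem{DK} P.~Dodos and V.~Kanellopoulos. Uniformity norms, their weaker versions, and applications. \emph{Acta Arith.}, 2022.
\bibitem{GLR} R.~L.~Graham, K.~Leeb and B.~L.~Rothschild. Ramsey's theorem for a class of categories. \emph{Adv. Math.}, 1972.
\bibitem{GT} B.~Green and T.~Tao. The distribution of polynomials over finite fields, with applications to the Gowers norms. \emph{Contrib. Discrete Math.}, 2009.
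\bibitem{Haah} J.~Haah. Towers of generalized divisible quantum codes. \emph{Phys. Rev. A}, 2018.
\bibitem{HHL} H.~Hatami, P.~Hatami and S.~Lovett. Higher-order Fourier analysis and applications. \emph{Found. Trends Theor. Comput. Sci.}, 2019.
\bibitem{HL} H.~Hatami and S.~Lovett. Correlation testing for affine invariant properties on $\F_p^n$ in the high error regime. \emph{STOC}, 2011; \emph{SIAM J. Comput.}, 2014.
\bibitem{HL13} H.~Hatami and S.~Lovett. Estimating the distance from testable affine-invariant properties. \emph{FOCS}, 2013.
\bibitem{Janzer} O.~Janzer. Polynomial bound for the partition rank vs the analytic rank of tensors. \emph{Discrete Anal.}, 2020.
\bibitem{KLMZ} G.~Kalai, N.~Lifshitz, D.~Minzer and T.~Ziegler. A dense model theorem for the Boolean slice. \emph{FOCS}, 2024.
\bibitem{LMS} S.~Lovett, R.~Meshulam and A.~Samorodnitsky. Inverse conjecture for the Gowers norm is false. \emph{Theory Comput.}, 2011.
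\bibitem{Mil} L.~Mili\'cevi\'c. Polynomial bound for partition rank in terms of analytic rank. \emph{Geom. Funct. Anal.}, 2019.
\bibitem{Sam} A.~Samorodnitsky. Low-degree tests at large distances. \emph{STOC}, 2007.
\bibitem{TZ} T.~Tao and T.~Ziegler. The inverse conjecture for the Gowers norm over finite fields in low characteristic. \emph{Ann. Comb.}, 2012.
\bibitem{Tidor} J.~Tidor. Quantitative bounds for the $U^4$-inverse theorem over low characteristic finite fields. \emph{Discrete Anal.}, 2022.
\end{thebibliography}
\end{document}
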